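\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fB}{\mathcal{B}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\Cee}{\mathbb{C}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\bl}{\mathrm{L}}
\newcommand{\fal}{\mathrm{A}}
\newcommand{\fsal}{\mathrm{B}}
\newcommand{\mul}{\mathrm{M}}
\newcommand{\ub}{\mathrm{UB}}
\newcommand{\pre}{\mathrm{Q}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
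\newcommand{\mnorm}[2]{\left\Vert#2\right\Vert_{\mathrm{M}_{#1}}}

\begin{document}

\title[Herz--Schur multipliers and bounded representations]
{Herz--Schur multipliers and uniformly bounded representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally compact group $G$ is amenable if and only if each of its Herz--Schur
multipliers is a coefficient of a uniformly bounded representation on a Hilbert space.
More precisely, if $G$ is not amenable, then there is a $d$ for which a generic element of the
Herz--Schur closure of the Fourier algebra lies outside Pisier's space $\mul_d(G)$, and $d=3$ serves
whenever $G$ is not discrete. This extends to all non-amenable groups a theorem proved by Haagerup
and by Pisier for free groups, and by Steenstrup for rank one Lie groups. It also sharpens the
amenability criterion of Bo\.zejko, Losert and Ruan. We deduce that the predual of the Herz--Schur
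multipliers is isomorphic to an operator algebra, under convolution, exactly when $G$ is amenable.
\end{abstract}

\maketitle

In \cite{decanniereh}, De Canni\`ere and Haagerup showed that the coefficients of uniformly bounded
representations of a locally compact group $G$ act as completely bounded multipliers of the Fourier
algebra $\fal(G)$. By \cite{bozejkof}, the completely bounded multipliers are the same as the
Herz--Schur multipliers, whose space we denote by $\mul_2(G)$. Let $\ub(G)$ be the space of
coefficients of strongly continuous uniformly bounded representations on Hilbert spaces, and let
$\fsal(G)$ be the Fourier--Stieltjes algebra. Then
\begin{equation}\label{eq:chain}
\fsal(G)\subseteq\ub(G)\subseteq\mul_2(G).
\end{equation}
The two ends of this chain are compared by the following result.

\begin{theorem}\label{theo:boz}
Let $G$ be a locally compact group.

{\bf (a)} If $G$ is amenable, then $\fsal(G)=\mul_2(G)$.

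{\bf (b)} If $G$ is not amenable, then $\fsal(G)\neq\mul_2(G)$.
\end{theorem}

Part (a) may be found in \cite{decanniereh}. Part (b) is due to Bo\.zejko \cite{bozejko} for discrete
groups. The general case rests on an unpublished modification, due to Losert and to Ruan, of an
argument in \cite{losert}; see the remark which follows \cite[Theorem 1.1]{pisierS}.

Thus for non-amenable $G$ at least one inclusion in (\ref{eq:chain}) is proper, but Theorem
\ref{theo:boz} does not tell us which. The first inclusion belongs to Dixmier's similarity problem.
That problem was recently solved for discrete groups in \cite{openai}, and to our knowledge it remains
open for locally compact groups (see \cite{gheysensm}). We are concerned with the second inclusion:
{\it for which groups is every Herz--Schur multiplier a coefficient of a uniformly bounded
representation?} We show that the answer is the amenable groups, with no further hypothesis on $G$
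(Corollary \ref{cor:main}).

For a time it was not known whether the second inclusion could ever be proper. Haagerup proved that it
is proper for free groups; see \cite{haagerupss}. Steenstrup \cite{steenstrup} obtained the same
conclusion for simple Lie groups of real rank one with finite centre. Both arguments depend on
computing multiplier norms of spherical functions. Pisier \cite{pisierS} placed a decreasing sequence
of spaces $\mul_d(G)$ between $\mul_2(G)$ and $\ub(G)$, and reproved Haagerup's theorem by showing that
these spaces are distinct for the free group on infinitely many generators. We know of no earlier
result for discrete groups without free subgroups, nor for totally disconnected groups in general.
Our Theorem \ref{theo:main} shows that $\mul_2(G)\neq\mul_3(G)$ for every non-amenable group which is
not discrete. For a non-amenable discrete group it gives $\mul_2(G)\neq\mul_d(G)$, with an explicit $d$
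depending on $G$. At the end of the paper we draw consequences for similarity degrees and for the
predual of $\mul_2(G)$.

Our approach has points in common with the work of Lee, Samei and Spronk \cite{leess} on the similarity problem
for $\fal(G)$. Following Pisier \cite{pisier}, they read a question on representations as one on the
multiplication map of a Haagerup tensor power. They settle it on the dual side, by testing against
unit vectors in $\bl^2(G)$ whose supports shrink to the identity. In \cite{leess} a single vector must
serve many group elements at once, so it has to be almost invariant under conjugation, and this
restricts the group. We attach to each group element a vector of its own, each at a much smaller scale
than the one before. No centrality is then needed. A product of three factors can tell the scales
apart, whereas on a non-amenable group a product of two cannot.

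The next section recalls the spaces $\mul_d(G)$ and provides the two tests which we use. The main
theorem is proved in the section after it.

\section{Pisier's spaces of multipliers}

Throughout, $ds$ denotes a left Haar measure on $G$, $|E|$ the measure of a set $E$, and $\Delta$ the
modular function. We write $\lam$ for the left regular representation. For a representation $\pi$ we
put $|\pi|=\sup_{s\in G}\|\pi(s)\|$.

\begin{definition}
Let $d\geq2$. A continuous function $\phi:G\to\Cee$ belongs to $\mul_d(G)$ if there are Hilbert spaces
$\fH_0=\Cee,\fH_1,\dots,\fH_{d-1},\fH_d=\Cee$ and bounded functions $T_k:G\to\fB(\fH_k,\fH_{k-1})$ such
that
\begin{equation}\label{eq:factor}
\phi(t_1t_2\cdots t_d)=T_1(t_1)T_2(t_2)\cdots T_d(t_d)\quad\text{for all }t_1,\dots,t_d\text{ in }G.
\end{equation}
The norm $\mnorm{d}{\phi}$ is the infimum of $\prod_k\sup_t\|T_k(t)\|$ over all such factorizations.
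\end{definition}

No regularity is asked of the functions $T_k$. For $d=2$ we obtain the Banach space of Herz--Schur
multipliers \cite{bozejkof,jolissaint}, and we let $\fal_{\cb}(G)$ denote the closure of $\fal(G)$ in
it. We have $\norm{\phi}_\infty\leq\mnorm{2}{\phi}\leq\mnorm{3}{\phi}\leq\cdots$. If $\pi$ is strongly
continuous and uniformly bounded, then
\begin{equation}\label{eq:coeff}
\mnorm{d}{\langle\pi(\cdot)\xi|\eta\rangle}\leq|\pi|^d\|\xi\|\|\eta\|.
\end{equation}
Hence $\ub(G)\subseteq\mul_d(G)$ for every $d$.

Let $m_d$ be the multiplication map on the $d$-fold tensor power of $\ell^1(G)$. Then $\mnorm{d}{\phi}$
is the norm of the functional $\phi\circ m_d$ for the Haagerup tensor norm; see \cite{pisier,pisierS}.
So a lower bound for $\mnorm{d}{\phi}$ comes from any tensor of small Haagerup norm. We need two
families of such tensors, and we estimate both directly from (\ref{eq:factor}).

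The first is the multilinear form of Bohnenblust and Hille \cite{bohnenblusth}, which also appears in
quantum query complexity under the name of forrelation \cite{aaronsona}. Let
$F=[e^{2\pi\sqrt{-1}jk/N}]_{j,k=1}^N$, so that $\|F\|=\sqrt N$.

\begin{lemma}\label{lem:chain}
Let $s_1,\dots,s_N\in G$ and $\eps^1,\dots,\eps^d\in\{-1,1\}^N$. Then for $\phi$ in $\mul_d(G)$ we have
\[
\Bigl|\sum_{i_1,\dots,i_d=1}^N\eps^1_{i_1}F_{i_1i_2}\eps^2_{i_2}\cdots F_{i_{d-1}i_d}\eps^d_{i_d}\,
\phi(s_{i_1}\cdots s_{i_d})\Bigr|\leq N^{(d+1)/2}\mnorm{d}{\phi}.
\]
\end{lemma}

\begin{proof}
Given (\ref{eq:factor}), let $D_k$ be the diagonal operator matrix with entries $\eps^k_iT_k(s_i)$. Let
$\mathbf 1$ be the column of $N$ ones. The sum in question is
\[
\mathbf 1^*D_1(F\otimes I)D_2(F\otimes I)\cdots(F\otimes I)D_d\mathbf 1.
\]
There are $d-1$ factors $F\otimes I$, and $\|\mathbf 1\|^2=N$.
\end{proof}

The second family lives near the identity. Let $R_t\zeta(y)=\zeta(yt)$ on $\bl^2(G)$, so that
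\[
\|R_t\|=\Delta(t)^{-1/2}\quad\text{and}\quad R_t^*=\Delta(t)^{-1}R_{t^{-1}}.
\]
For $f$ in $\fC_c(G)$ put $R(f)=\int_Gf(t)R_t\,dt$.

\begin{lemma}\label{lem:three}
Let $V$ be a compact neighbourhood of $e$. Let $f_1,\dots,f_N$ be real continuous functions supported in
$V$, with $\|\sum_jR(f_j)^*R(f_j)\|\leq B$. Then for all $g_1,\dots,g_N$ in $G$ and $\phi$ in $\mul_3(G)$
we have
\[
\Bigl|\sum_{j=1}^N\int_G\int_Gf_j(s)f_j(t)\,\phi(s^{-1}g_jt)\,ds\,dt\Bigr|
\leq B\frac{|V^2|}{|V|}\mnorm{3}{\phi}.
\]
\end{lemma}

\begin{proof}
Let $\kappa>\mnorm{3}{\phi}$. We may write
\[
\phi(x^{-1}gz)=\langle T(g)b(z)|a(x)\rangle,\qquad \|a(x)\|\leq1,\ \|b(z)\|\leq1,\ \|T(g)\|\leq\kappa.
\]
Project the values of $a$ onto the closed span of the vectors $T(g)b(z)$. Then project the values of $b$
onto the closed span of the vectors $T(g)^*a(x)$. The formula is unaffected. Since $\phi$ is continuous,
the bounded functions $a$ and $b$ are now weakly continuous. So we may form the weak integrals
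\[
a_j(y)=\int_Gf_j(s)a(ys)\,ds\quad\text{and}\quad b_j(y)=\int_Gf_j(t)b(yt)\,dt.
\]
Let $I$ denote the sum to be estimated. For every $y$ in $G$ we have
$s^{-1}g_jt=(ys)^{-1}(yg_jy^{-1})(yt)$, and hence
\begin{equation}\label{eq:anyy}
|I|=\Bigl|\sum_j\langle T(yg_jy^{-1})b_j(y)|a_j(y)\rangle\Bigr|
\leq\frac{\kappa}{2}\sum_j\bigl(\|a_j(y)\|^2+\|b_j(y)\|^2\bigr).
\end{equation}

Fix an orthonormal basis $(e_\iota)$ of the space in which $b$ takes its values, and let
$b^\iota=1_{V^2}\langle b(\cdot)|e_\iota\rangle$. For $y$ in $V$ we have
$\langle b_j(y)|e_\iota\rangle=R(f_j)b^\iota(y)$, and the left side is continuous in $y$. Arbitrary sums
of non-negative continuous functions may be integrated term by term against a Radon measure. Thus
\[
\int_V\sum_j\|b_j(y)\|^2\,dy\leq\sum_\iota\sum_j\|R(f_j)b^\iota\|_2^2
\leq B\sum_\iota\|b^\iota\|_2^2\leq B|V^2|.
\]
The same bound holds for $a$. Averaging (\ref{eq:anyy}) over $y$ in $V$ gives
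$|I|\leq\kappa B|V^2|/|V|$.
\end{proof}

\section{Multipliers of non-amenable groups}

Non-amenability will be used only through the following positive function. Its construction, and the
Harnack inequality (b), are standard in the theory of random walks.

\begin{proposition}\label{prop:potential}
Let $G$ be a non-amenable locally compact group. There are a compact symmetric neighbourhood $V$ of $e$,
a compactly supported symmetric probability measure $\nu$, constants $0<\theta<1\leq C$, and a Borel
function $h:G\to(0,\infty)$ such that for all $x$ in $G$

{\bf (a)} $\int_Gh(xs)\,d\nu(s)\leq\theta h(x)$; and

{\bf (b)} $C^{-1}h(x)\leq h(xt)\leq Ch(x)$ for all $t$ in $V$.

\noindent If $G$ is discrete, then $\nu$ may be taken to be the uniform measure on $V$.
\end{proposition}

\begin{proof}
Amenability passes to directed unions of open subgroups. So we may choose $V$ for which the open
subgroup $G_0=\bigcup_nV^n$ is not amenable. Let $\nu$ be a symmetric probability measure on $G_0$ whose
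density is continuous, compactly supported and strictly positive on $V$. In the discrete case we take
the uniform measure on $V$. Let
\[
P\zeta(x)=\int\zeta(xs)\,d\nu(s).
\]
On the $\bl^2$-space of a right Haar measure of $G_0$, the operator $P$ is self-adjoint and unitarily
equivalent to $\lam_{G_0}(\nu)$. Kesten's criterion \cite[\S G.4]{bekkahv} gives $\|P\|<1$. Fix $\theta$
with $\|P\|<\theta<1$ and a non-zero $\zeta\geq0$ in $\fC_c(G_0)$. Define
\[
h=\sum_{n=1}^\infty\theta^{-n}P^n\zeta\quad\text{on }G_0.
\]
This function is lower semicontinuous, square integrable and not almost everywhere zero. Also
$Ph\leq\theta h$ at every point.

The compact set $V\supp\nu$ lies in some $V^k$, and the density of $\nu^{*k}$ is continuous and strictly
positive on $V^k$. Hence there is a $C\geq1$ with $\delta_t*\nu\leq C\nu^{*k}$ for all $t$ in $V$. For
such $t$,
\[
h(xt)=\sum_{n=1}^\infty\theta^{-n}\int P^{n-1}\zeta(xts)\,d\nu(s)\leq CP^{k-1}h(x)\leq Ch(x).
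\]
As $V$ is symmetric, this gives (b) on $G_0$. Since $0<h<\infty$ at some point and $V$ generates $G_0$,
we have $0<h<\infty$ on all of $G_0$. Finally, choose representatives $a$ of the left cosets of $G_0$, and
set $h(ax)=h(x)$ for $x$ in $G_0$.
\end{proof}

We come to our main theorem.

\begin{theorem}\label{theo:main}
Let $G$ be a non-amenable locally compact group. If $G$ is not discrete, let $d=3$. If $G$ is discrete,
let $d\geq3$ be any integer with $|V|\theta^d<1$, where $V$ and $\theta$ are as in Proposition
\ref{prop:potential} and $|V|$ is the cardinality of $V$. Then

{\bf (a)} the ratio $\mnorm{d}{u}/\mnorm{2}{u}$ is unbounded on the non-zero compactly supported elements
$u$ of $\fal(G)$; and

{\bf (b)} there is a dense $G_\delta$ subset of $\fal_{\cb}(G)$ which is disjoint from $\mul_d(G)$, and
hence from $\ub(G)$.
\end{theorem}

\begin{remark}\label{rem:compare}
{\bf (i)} Since $\fsal(G)\subseteq\mul_d(G)$, the theorem contains Theorem \ref{theo:boz} (b), which is
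not used in the proof.

{\bf (ii)} Suppose that $G$ is discrete and contains a non-abelian free group. Let $V$ consist of $e$, of
$k$ free elements, and of their inverses. Then $\|P\|\leq(1+2\sqrt{2k-1})/(2k+1)$, so for large $k$ we can
arrange that $|V|\theta^3<1$. Thus we recover Pisier's result \cite{pisierS} that
$\mul_2(G)\neq\mul_3(G)$ for free groups.
\end{remark}

\begin{proof}[Proof of Theorem \ref{theo:main}]
For each $\ell\geq1$ we shall find a functional $\Lambda_\ell$, given by integration against a finite
measure on $G$, and a compactly supported $u_\ell$ in $\fal(G)$, such that
\begin{equation}\label{eq:goal}
|\Lambda_\ell(\phi)|\leq\mnorm{d}{\phi}\ \text{ for all }\phi\text{ in }\mul_d(G),
\quad\text{and}\quad
\lim_{\ell\to\infty}\frac{|\Lambda_\ell(u_\ell)|}{\mnorm{2}{u_\ell}}=\infty.
\end{equation}
This gives (a) at once. It also shows that the $\Lambda_\ell$ are continuous functionals on
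$\fal_{\cb}(G)$ with unbounded norms. By the Banach--Steinhaus theorem,
$\sup_\ell|\Lambda_\ell(\phi)|=\infty$ for all $\phi$ in a dense $G_\delta$ subset of $\fal_{\cb}(G)$. No such
$\phi$ lies in $\mul_d(G)$, which gives (b).

Let $V,\nu,\theta,C$ and $h$ be as in Proposition \ref{prop:potential}, and fix $\ell$.

\medskip
{\it The non-discrete case.}
We first replace $\nu^{*\ell}$ by a finitely supported measure. By compactness there are distinct
$g_1,\dots,g_N$ in $G$ and a Borel partition $E_1,\dots,E_N$ of $\supp\nu^{*\ell}$ with
$E_j\subseteq g_jV\cap Vg_j$. Let $p_j=\nu^{*\ell}(E_j)$, so $\sum_jp_j=1$. For $s$ in $E_j$ we have
$g_j\in sV$ and $g_j^{-1}\in s^{-1}V$. Hence $h(xg_j)\leq Ch(xs)$ and $h(xg_j^{-1})\leq Ch(xs^{-1})$ for all
$x$. Since $\nu^{*\ell}$ is symmetric, integration gives
\begin{equation}\label{eq:discretized}
\sum_jp_jh(xg_j)\leq C\theta^\ell h(x)\quad\text{and}\quad
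\sum_jp_jh(xg_j^{-1})\leq C\theta^\ell h(x).
\end{equation}
Choose a compact symmetric neighbourhood $U\subseteq V$ of $e$ so small that $\frac12\leq\Delta\leq2$ on
$U$, and
\begin{equation}\label{eq:small}
g_jUg_j^{-1}\subseteq V\text{ for all }j,\qquad Ug_jU\cap g_iU^2=\varnothing\text{ for }i\neq j.
\end{equation}

Let $\xi_1,\dots,\xi_N$ be unit vectors in $\bl^2(G)$ supported in $U$, to be specified below, and set
\[
u_\ell(g)=\sum_{j=1}^Np_j\langle\lam(g_j^{-1}g)\xi_j|\xi_j\rangle.
\]
This is a compactly supported element of $\fal(G)$. We claim that, whatever the vectors $\xi_j$ may be,
\begin{equation}\label{eq:upper}
\mnorm{2}{u_\ell}\leq C^3\theta^\ell.
\end{equation}
Let $w_j(z)=\bigl(h(z)/h(zg_j^{-1})\bigr)^{1/2}$. Then for $x,y$ in $G$ we have
\begin{equation}\label{eq:twofactor}
u_\ell(x^{-1}y)=\sum_jp_j\langle w_j^{-1}\lam(y)\xi_j\,|\,w_j\lam(xg_j)\xi_j\rangle.
\end{equation}
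The vectors $\lam(xg_j)\xi_j$ and $\lam(y)\xi_j$ are supported in $xg_jU$ and $yU$, respectively. For $t$
in $U$, both $t$ and $t'=g_jtg_j^{-1}$ lie in $V$. So Proposition \ref{prop:potential} (b) gives
\[
w_j(xg_jt)^2=\frac{h(xg_jt)}{h(xt')}\leq C^2\frac{h(xg_j)}{h(x)},\qquad
w_j(yt)^{-2}=\frac{h(yg_j^{-1}t')}{h(yt)}\leq C^2\frac{h(yg_j^{-1})}{h(y)}.
\]
Together with (\ref{eq:discretized}), these yield
\[
\sum_jp_j\|w_j\lam(xg_j)\xi_j\|_2^2\leq C^3\theta^\ell
\quad\text{and}\quad
\sum_jp_j\|w_j^{-1}\lam(y)\xi_j\|_2^2\leq C^3\theta^\ell.
\]
Thus (\ref{eq:twofactor}) is a factorization through $\bl^2(G)^N$ which proves (\ref{eq:upper}).

Next we choose the vectors $\xi_j$ recursively, together with real functions $f_j$ in $\fC_c(G)$
supported in $U$. Suppose that $f_1,\dots,f_{j-1}$ have been chosen. For $i<j$ the operator
$R(f_i)R_t^*$ equals $R(f_i(\cdot\,t))$, so it depends norm-continuously on $t$. Hence there is a
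neighbourhood $U_j\subseteq U$ of $e$ such that
\begin{equation}\label{eq:flat}
\|R(f_i)R_t^*-R(f_i)\|\leq\frac1{2N}\quad\text{for }t\text{ in }U_j\text{ and }i<j.
\end{equation}
Take $v_j\geq0$ in $\fC_c(G)$, supported in $U_j$, with $\int_Gv_j=1$. For $v$ in $\fC_c(G)$ and a unit
vector $\xi$ supported in $U$, Minkowski's inequality gives
\[
\|\lam(v)\xi\|_2=\|v*\xi\|_2\leq\|v\|_2\int_G\Delta(t)^{-1/2}|\xi(t)|\,dt
\leq\sqrt2\,\|v\|_2\,|\supp\xi|^{1/2}.
\]
Since $G$ is not discrete, $e$ has neighbourhoods of arbitrarily small measure. Applying the last
estimate to $v_j$ and to $v_j*\delta_{g_j}$, we find a unit vector $\xi_j$ supported in $U$ with
\[
\|\lam(v_j)\xi_j\|_2\leq\tfrac1{10}\quad\text{and}\quad\|\lam(v_j)\lam(g_j)\xi_j\|_2\leq\tfrac1{10}.
\]
By strong continuity of $\lam$, there is then a $v_j'\geq0$ in $\fC_c(G)$, supported in $U_j$ and with
$\int_Gv_j'=1$, such that $\lam(v_j')$ moves each of $\xi_j$ and $\lam(g_j)\xi_j$ by at most $\frac1{10}$.
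Put $f_j=v_j'-v_j$. Then $\int_Gf_j=0$, $\|f_j\|_1\leq2$, and
\begin{equation}\label{eq:fix}
\|\lam(f_j)\xi_j-\xi_j\|_2\leq\tfrac15,\qquad
\|\lam(f_j)\lam(g_j)\xi_j-\lam(g_j)\xi_j\|_2\leq\tfrac15.
\end{equation}
This completes the recursion.

The operators $R(f_j)$ are almost orthogonal. Indeed, $\|R(f_j)\|\leq2\sqrt2$, and for $i<j$ it follows
from $\int_Gf_j=0$ and (\ref{eq:flat}) that
\[
\|R(f_i)R(f_j)^*\|=\norm{\int_Gf_j(t)\bigl(R(f_i)R_t^*-R(f_i)\bigr)\,dt}\leq\frac1N.
\]
Taking adjoints gives the same bound for $i>j$. Therefore
\[
\Bigl\|\sum_jR(f_j)^*R(f_j)\Bigr\|=\norm{\bigl[R(f_i)R(f_j)^*\bigr]_{i,j}}\leq8+1=9.
\]
By Lemma \ref{lem:three}, the functional
\[
\Lambda_\ell(\phi)=\frac{|V|}{9|V^2|}\sum_{j=1}^N\int_G\int_Gf_j(s)f_j(t)\,\phi(s^{-1}g_jt)\,ds\,dt
\]
satisfies the first condition in (\ref{eq:goal}), with $d=3$.

It remains to evaluate $\Lambda_\ell(u_\ell)$. The $i$th summand of $u_\ell$ vanishes off $g_iU^2$. So for
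$s,t$ in $U$, (\ref{eq:small}) gives
\[
u_\ell(s^{-1}g_jt)=p_j\langle\lam(g_j)\lam(t)\xi_j|\lam(s)\lam(g_j)\xi_j\rangle.
\]
Consequently
\[
\Lambda_\ell(u_\ell)=\frac{|V|}{9|V^2|}\sum_jp_j
\langle\lam(g_j)\lam(f_j)\xi_j|\lam(f_j)\lam(g_j)\xi_j\rangle.
\]
By (\ref{eq:fix}), both entries of the $j$th inner product are within $\frac15$ of the unit vector
$\lam(g_j)\xi_j$. Its real part is thus at least $1-\frac25-\frac1{25}>\frac12$. With (\ref{eq:upper}) we
obtain
\[
\frac{|\Lambda_\ell(u_\ell)|}{\mnorm{2}{u_\ell}}\geq\frac{|V|}{18C^3|V^2|}\,\theta^{-\ell},
\]
and (\ref{eq:goal}) follows.

\medskip
{\it The discrete case.}
Let $N=|V|^\ell$, and let $s_1,\dots,s_N$ list the products of $\ell$ elements of $V$, with multiplicity.
Let $n(g)$ be the number of tuples $(i_1,\dots,i_d)$ with $s_{i_1}\cdots s_{i_d}=g$. Then
$n=N^d\nu^{*\ell d}$. So $n$ is symmetric, $\sum_gn(g)=N^d$, and
\[
\sum_{g\in G}n(g)h(xg)\leq\kappa h(x)\text{ for all }x,\qquad\text{where }\kappa=N^d\theta^{\ell d}.
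\]
We claim that
\begin{equation}\label{eq:littlewood}
|u|^2\leq n\quad\text{implies}\quad\mnorm{2}{u}\leq2\sqrt\kappa.
\end{equation}
Write $u(x^{-1}y)=\alpha(x,y)+\beta(x,y)$, where $\alpha$ is supported on the pairs with $h(y)\geq h(x)$
and $\beta$ on the remaining pairs. Then
\[
\sum_y|\alpha(x,y)|^2\leq\sum_yn(x^{-1}y)\frac{h(y)}{h(x)}\leq\kappa,\qquad
\sum_x|\beta(x,y)|^2\leq\sum_xn(y^{-1}x)\frac{h(x)}{h(y)}\leq\kappa.
\]
In $\ell^2(G)\oplus\ell^2(G)$ we have
\[
u(x^{-1}y)=\bigl\langle\kappa^{1/2}\delta_y\oplus\beta(\cdot,y)\,\big|\,
\kappa^{-1/2}\overline{\alpha(x,\cdot)}\oplus\delta_x\bigr\rangle.
\]
The two vectors have norms at most $\sqrt{2\kappa}$ and $\sqrt2$, which proves (\ref{eq:littlewood}).

Now let $\eps^k_i$, for $1\leq k\leq d$ and $1\leq i\leq N$, be independent uniform random signs. Put
\[
X(g)=\sum_{s_{i_1}\cdots s_{i_d}=g}\eps^1_{i_1}F_{i_1i_2}\eps^2_{i_2}\cdots F_{i_{d-1}i_d}\eps^d_{i_d}.
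\]
Distinct tuples give orthogonal monomials in the signs, and the entries of $F$ are unimodular. Hence
$\Ee|X(g)|^2=n(g)$. If random variables $Y_i$ are independent of the signs $\eps_i$, then
\[
\Bigl\|\sum_i\eps_iY_i\Bigr\|_4^2\leq\sqrt3\,\Bigl\|\sum_i|Y_i|^2\Bigr\|_2\leq\sqrt3\sum_i\|Y_i\|_4^2.
\]
Applying this $d$ times gives $\|X(g)\|_4^2\leq3^{d/2}n(g)$. H\"older's inequality, in the form
$\|X(g)\|_2^3\leq\|X(g)\|_1\|X(g)\|_4^2$, now shows that $\Ee|X(g)|\geq3^{-d/2}n(g)^{1/2}$. So we may fix the
signs in such a way that
\[
\sum_gn(g)^{1/2}|X(g)|\geq3^{-d/2}N^d.
\]
Let
\[
\Lambda_\ell(\phi)=N^{-(d+1)/2}\sum_gX(g)\phi(g).
\]
By Lemma \ref{lem:chain}, this satisfies the first condition in (\ref{eq:goal}). Choose $u_\ell$ with
$|u_\ell|=n^{1/2}$ and $Xu_\ell\geq0$. It is finitely supported, and (\ref{eq:littlewood}) gives
\[
\frac{|\Lambda_\ell(u_\ell)|}{\mnorm{2}{u_\ell}}
\geq\frac{3^{-d/2}N^{(d-1)/2}}{2N^{d/2}\theta^{\ell d/2}}
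=\frac{3^{-d/2}}{2}\bigl(|V|\theta^d\bigr)^{-\ell/2}.
\]
This tends to infinity by the choice of $d$, so (\ref{eq:goal}) holds.
\end{proof}

\begin{remark}
The estimate (\ref{eq:littlewood}) is, up to its constant, the bound for Littlewood functions which
Bo\.zejko \cite{bozejko} used, following Varopoulos \cite{varopoulos}, to prove the discrete case of
Theorem \ref{theo:boz} (b); see \cite[\S2]{pisierS}. The difference lies in the choice of phases. Random
phases suffice to leave $\fsal(G)$, while we use the phases of the Bohnenblust--Hille form to leave
$\mul_d(G)$. In the non-discrete case the closest precedent is \cite{losert}. Mutually orthogonal states in
$\fal(G)$ which concentrate at the identity go back to Chou \cite{chou}.
\end{remark}

We can now answer the question posed in the introduction.

\begin{corollary}\label{cor:main}
The following conditions on a locally compact group $G$ are equivalent:

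{\bf (i)} $G$ is amenable;

{\bf (ii)} $\mul_2(G)=\ub(G)$; and

{\bf (iii)} $\mul_2(G)=\mul_d(G)$ for every $d$.

\noindent If $G$ is not discrete, then they are also equivalent to $\mul_2(G)=\mul_3(G)$.
\end{corollary}

\begin{proof}
Theorem \ref{theo:boz} (a) and (\ref{eq:chain}) show that (i) implies (ii), and (\ref{eq:coeff}) shows that
(ii) implies (iii). The remaining implications are given by Theorem \ref{theo:main} (b).
\end{proof}

Three factors suffice for discrete groups as well, provided we allow vector values. For a Hilbert space
$\fH$, let $\mul_d(G,\fH)$ consist of the weakly continuous functions $\phi:G\to\fH$ which admit a
factorization (\ref{eq:factor}) with $\fH_0=\fH$ and $\fH_d=\Cee$.

\begin{corollary}\label{cor:vector}
If $G$ is not amenable, then $\mul_2(G,\fH)\neq\mul_3(G,\fH)$ for some Hilbert space $\fH$.
\end{corollary}

\begin{proof}
If $G$ is not discrete, take $\fH=\Cee$. Let $G$ be discrete, and suppose that equality holds for all
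$\fH$. In particular $\mul_2(G)=\mul_3(G)$. Let $d\geq3$, and let $\phi$ in $\mul_d(G)$ be factored as in
(\ref{eq:factor}). Let $E$ be the projection of $\fH_{d-2}$ onto the orthogonal complement of the common
kernel of the functionals $T_1(t_1)\cdots T_{d-2}(t_{d-2})$. The values of these functionals at
$ET_{d-1}(s)T_d(t)$ are the numbers $\phi(t_1\cdots t_{d-2}st)$, so this vector depends only on $st$. Thus
\[
\psi(st)=ET_{d-1}(s)T_d(t)
\]
defines an element $\psi$ of $\mul_2(G,\fH_{d-2})$. By assumption $\psi$ has a factorization of length
three. Substituting it into
\[
\phi(t_1\cdots t_{d-2}g)=T_1(t_1)\cdots T_{d-2}(t_{d-2})\psi(g)
\]
shows that $\phi\in\mul_{d+1}(G)$. By induction $\mul_2(G)=\mul_d(G)$ for all $d$, which contradicts
Corollary \ref{cor:main}.
\end{proof}

We have not been able to take $\fH=\Cee$ for all discrete groups, though we expect this to be possible.

\begin{conjecture}
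Every non-amenable discrete group $G$ satisfies $\mul_2(G)\neq\mul_3(G)$.
\end{conjecture}

\section{Similarity degree and operator algebras}

We finish with two further characterizations of amenability. Pisier \cite{pisier} proved that $G$ is
amenable if each uniformly bounded representation $\pi$ can be made unitary by a similarity of condition
number at most $K|\pi|^\alpha$, where $\alpha<3$; see \cite{pisierS,leess} for the locally compact case. We
show that it is enough to bring $|\pi|$ below any fixed bound.

Let $\pre(G)$ be the completion of $\bl^1(G)$ for the norm
\[
\|f\|_{\pre}=\sup\Bigl\{\Bigl|\int_Gf\phi\Bigr|:\mnorm{2}{\phi}\leq1\Bigr\}.
\]
This is the standard predual of $\mul_2(G)$ \cite{decanniereh}.

\begin{proposition}\label{prop:degree}
The following conditions on a locally compact group $G$ are equivalent:

{\bf (i)} $G$ is amenable;

{\bf (ii)} there are constants $b,K\geq1$ and $0\leq\alpha<3$ such that each strongly continuous uniformly
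bounded representation $\pi$ of $G$ on a Hilbert space admits an invertible $S$ with
\[
|S\pi(\cdot)S^{-1}|\leq b\quad\text{and}\quad\|S\|\|S^{-1}\|\leq K|\pi|^\alpha;
\]

{\bf (iii)} convolution extends continuously to $\pre(G)$, and the resulting Banach algebra is isomorphic
to an operator algebra.
\end{proposition}

\begin{proof}
If $G$ is amenable, then (ii) holds with $b=K=1$ and $\alpha=2$, by the theorem of Day and Dixmier
\cite[Theorem 0.1]{pisierS}. Also (iii) holds, since Theorem \ref{theo:boz} (a) identifies $\pre(G)$ with
$\mathrm{C}^*(G)$.

Assume (ii). For $u$ in $\fal(G)$ and $c\geq1$, let $\|u\|_{(c)}$ be the infimum of $\|\xi\|\|\eta\|$ over
all expressions $u=\langle\pi(\cdot)\xi|\eta\rangle$ with $|\pi|\leq c$. It makes no difference whether $\pi$
is required to be strongly continuous. Indeed, restrict $\pi$ to the closed span of $\pi(G)\xi$, and divide
by the subspace of vectors $\zeta$ with $\langle\pi(\cdot)\zeta|\eta\rangle=0$. The resulting representation
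has a total set of vectors and a total set of functionals whose coefficients are two-sided translates of
$u$. So it is weakly continuous, and hence strongly continuous.

We may therefore apply the Key Lemma of \cite[\S2]{pisierS} to $G$ as a discrete group. For $c\geq2b$ it
states that
\[
\|u\|_{(c)}\leq2\mnorm{2}{u}+2(b/c)^3\|u\|_{(b)}.
\]
On the other hand, (ii) gives $\|u\|_{(b)}\leq Kc^\alpha\|u\|_{(c)}$. Fix $c\geq2b$ so large that
$2Kb^3c^{\alpha-3}\leq\frac12$. Since $\|u\|_{(b)}$ is finite, we obtain
$\|u\|_{(b)}\leq4Kc^\alpha\mnorm{2}{u}$. By (\ref{eq:coeff}),
\[
\mnorm{d}{u}\leq4Kc^\alpha b^d\mnorm{2}{u}\quad\text{for all }d\text{ and all }u\text{ in }\fal(G).
\]
Theorem \ref{theo:main} (a) now shows that $G$ is amenable.

Assume (iii), and realize $\pre(G)$ isomorphically as a closed subalgebra of a C*-algebra. Each $\phi$ in
$\mul_2(G)$ defines a bounded functional on $\pre(G)$. This functional extends to the C*-algebra, where it
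is a coefficient of a $*$-representation. Hence there are a bounded homomorphism
$\sigma:\bl^1(G)\to\fB(\fH)$ and vectors $\xi,\eta$ such that
\[
\int_Gf\phi=\langle\sigma(f)\xi|\eta\rangle\quad\text{for all }f\text{ in }\bl^1(G).
\]
Let $\fH_e$ be the closed span of $\sigma(\bl^1(G))\fH$. The formula
$\pi(s)\sigma(f)\zeta=\sigma(\delta_s*f)\zeta$ defines a strongly continuous representation $\pi$ on $\fH_e$
with $|\pi|\leq\|\sigma\|$, whose integrated form is $\sigma(\cdot)|_{\fH_e}$. Let $(e_i)$ be a contractive
approximate identity for $\bl^1(G)$, and let $\xi_0$ in $\fH_e$ be a weak cluster point of
$(\sigma(e_i)\xi)$. Then $\sigma(f)\xi_0=\sigma(f)\xi$ for all $f$, so
$\phi=\langle\pi(\cdot)\xi_0|\eta\rangle$. Thus $\mul_2(G)=\ub(G)$, and $G$ is amenable by Corollary
\ref{cor:main}.
\end{proof}

\end{document}
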